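# Non-polynomial character counts for Sylow p-subgroups of Chevalley groups: the conjectures of Lehrer and Isaacs are false

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $U_n(q)$ be the unitriangular group, and let $N_{n,d}(q)$ be the number of its irreducible characters of degree $q^d$. Lehrer [L] conjectured that $N_{n,d}$ is a polynomial in $q$. Isaacs [I] conjectured that it is a polynomial in $q-1$ with nonnegative coefficients.

Himstedt, Le and Magaard [HLM1] classified the irreducible characters of a Sylow $p$-subgroup $U$ of $D_4(q)$ by means of root subgroups, and proved the analogue of Isaacs' conjecture family by family. In [HLM2] they partitioned $\mathrm{Irr}(U)$, in every type, into families $\mathrm{Irr}(U)_\Sigma$. Here $\Sigma$ is the set of maximal roots among those whose root subgroups are not in the kernel.

The best previous results on these counts are positive.

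- Isaacs' conjecture holds for $n\le13$ (Evseev [E]) and for $d\le8$ (Marberg [M]).
- For large $p$ its analogue holds in all types of rank at most 8, except possibly $E_8$ (Goodwin–Mosch–Röhrle [GMR]).
- The characters for $D_6$ and $E_6$ are classified for all $p$ (Le–Magaard–Paolini [LMP]).
- The smallest and largest degrees in classical types are treated in [IP, IV].

Halasi and Pálfy [HP] found pattern groups with non-polynomial class number, and Pak and Soffer [PS] showed that such a group occurs in a recursion for $U_{59}(q)$. Such contributions might cancel, however, and both conjectures remained open (see [HY]). We rule out the cancellation.

**Theorem A.** For every sufficiently large $n$ there is a $d$ such that no polynomial agrees with $N_{n,d}(q)$ for all sufficiently large primes $q$. In particular, the conjectures of Lehrer and Isaacs are false.

**Corollary B.** For every sufficiently large $n$, the family-by-family polynomiality of [HLM1] fails in type $D_n$, and in types $B_n$ and $C_n$. For some $\Sigma$ and $d$, the number of characters of degree $q^d$ in $\mathrm{Irr}(U)_\Sigma$ is not a polynomial in $q$, even on large primes.

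The corollary follows because $U_n(q)$ is a quotient of $U$, and its characters form the union of the families with $\Sigma$ in the standard subsystem $A_{n-1}$.

We do not compute an explicit $n$. We also do not settle Higman's conjecture on $\sum_dN_{n,d}$, or the count summed over all families in types $B$, $C$, $D$.

**Outline.** We expand around $q=1$ and isolate the first order at which a non-polynomial term can occur. A pole of a generating function in $n$ reduces the problem to a sum over paths of lattices (§§3–5). In large rank this sum is governed by ten flags in a projective plane (§§6–7). There the first non-polynomial terms all come from the Möbius–Kantor configuration, and they all have the same sign (§8).

## 2. Tame functions and incidence counts

Throughout, $q$ is a large prime, $\mathbb F=\mathbb F_q$ and $v=q-1$. Functions that agree for all large primes are identified. Put $\chi(q)=\pm1$ for $q\equiv\pm1\pmod3$.

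Let $\mathcal P\subset\mathbb Q(q)$ be the ring of rational functions with no pole at 1. Its elements, and polynomials in $t$ over it, are called *tame*. Let $R$ be the $\mathcal P$-span of the integer-valued functions.

By Dirichlet's theorem, each value of $\chi$ is taken on a sequence of primes tending 5-adically to 1. Every element of $R$ is 5-adically bounded on such a sequence. Hence $\mathcal P\cap v^kR=v^k\mathcal P$ and $v^2\chi\notin\mathcal P+v^3R$. Fix a $\mathbb Q$-linear map
$$\alpha:R\to\mathbb Q,\qquad \alpha(\mathcal P+v^3R)=0,\qquad \alpha(v^2\chi)=1,$$
and apply it coefficientwise in $t$. Then
$$\alpha(gf)=g(1)\alpha(f)\qquad(g\in\mathcal P,\ f\in\mathcal P+v^2R).\tag{1}$$

Consider a bipartite graph whose vertices are called points and lines. A *realization* is an incidence-preserving map to $\mathbb P^2(\mathbb F)$. The following argument is Glynn's [G].

**Lemma 1.**
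(a) If the graph has at most seven points or at most seven lines, its number of realizations is polynomial in $q$. This remains true if coincidences, non-coincidences and non-incidences are prescribed.

(b) Let $\mathcal T$ be a set of triples in $\mathbb Z/8$. Count the 8-tuples of distinct lines in which every triple of $\mathcal T$ is concurrent. This number is polynomial, unless $\mathcal T$ is isomorphic to
$$\mathrm{MK}=\{\{i,i+1,i+3\}:i\in\mathbb Z/8\}.$$
In that case it is a polynomial plus $|\mathrm{PGL}_3(q)|\,\chi$.

*Proof.* (a) By inclusion–exclusion and duality, it suffices to count all realizations when there are at most seven lines. Use induction on the number of vertices.

A vertex of degree at most 2 can be removed, since it has $q^2+q+1$, $q+1$ or $1+q\cdot[\text{its neighbours coincide}]$ positions. In a realized 4-cycle, the two points or the two lines coincide, so inclusion–exclusion applies. If neither reduction is available, each line meets six others and the graph is the Fano plane. This has no injective realization for odd $q$, and the other realizations are counted by smaller graphs.

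(b) Merge triples that share two lines. This gives a graph without 4-cycles whose points have degree at least 3. If some line has degree at most 2, remove it and use (a).

Otherwise no point has degree at least 4, since the lines through it would require eight distinct pairs among at most four other lines. So the graph is the unique configuration $8_3$, namely MK.

In an injective realization, the elements $0,1,4,5$ are in general position. Give them coordinates $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$. Then $3,2,6,7$ are $(1,x,0)$, $(0,1-x,1)$, $(1,x,x)$, $(1-x,1-x,1)$. The last condition is $x^2-x+1=0$, which has $1+\chi$ roots. ∎

## 3. Coadjoint orbits and set partitions

Now let $U=U_n(q)$. Let $\mathfrak u\subset\mathfrak b$ be the strictly upper and the upper triangular matrices, and put $F_a=\langle e_1,\dots,e_a\rangle$. For $\xi\in\mathfrak{gl}_n/\mathfrak b$, let $2d(\xi)$ be the rank of the form $\mathrm{tr}(\xi[g,g'])$ on $\mathfrak u$. For $q\ge n$, the orbit method [K] matches irreducible characters with coadjoint orbits. The orbit of $\xi$ has size $q^{2d(\xi)}$ and gives a character of degree $q^{d(\xi)}$.

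Let $\sigma$ be a set partition of $[n]$. We call its blocks *chains*. An *arc* $(i,k)$ joins consecutive elements of a chain, and $a(\sigma)$ is the number of arcs. The *height* of one of the $n+1$ gaps is the number of arcs over it.

If $\sigma$ has no singletons, its *word* records whether each vertex opens a chain ($\mathsf O$), closes one ($\mathsf C$), or does neither ($\mathsf M$). Let $\xi_\sigma=\sum_{(i,k)}E_{ki}$, summed over arcs.

The two-sided Borel orbits on $\mathfrak{gl}_n/\mathfrak b$ are represented by the $\xi_\sigma$. Their sizes are $v^{a(\sigma)}q^{\kappa(\sigma)}$, where $\kappa=2\sum_{(i,k)}(k-i-1)-\#\{\text{crossings}\}$; see [A, DI]. Therefore
$$N_n:=\sum_dN_{n,d}\,t^d=\sum_\sigma v^{a(\sigma)}q^{\kappa(\sigma)}W_\sigma(t/q^2),\qquad W_\sigma(t)=\frac1{|U|}\sum_{u\in U}t^{d(\xi_\sigma u)}.\tag2$$

Suppose that $\xi$ and the flag split into summands $X,Y,\dots$. Then
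$$d(\xi)=\sum_X d(X)+\sum_{\{X,Y\}}d(X,Y),$$
where $d(X,Y)$ is the rank of $g\mapsto[\xi,g]\bmod\mathfrak b$ on $\mathfrak u\cap\mathrm{Hom}(Y,X)$.

Let $Y$ be a single chain $y_1\mapsto\dots\mapsto y_k\mapsto0$, with $a_j$ basis vectors of $X$ preceding $y_j$. Put $a_{k+1}=a_k$ and let $F_\bullet$ denote the flag of $X$. The kernel consists of the sequences $g_j\in F_{a_j}$ with $g_{j+1}-\xi g_j\in F_{a_j}$ and $g_{k+1}=0$. Solving successively gives
$$d(X,Y)=a_k-a_1+\sum_{j=1}^k\dim\frac{\xi S_j+F_{a_{j+1}}}{F_{a_{j+1}}},\tag3$$
where $S_1=F_{a_1}$ and $S_{j+1}=F_{a_{j+1}}\cap(\xi S_j+F_{a_j})$.

**Lemma 2.**
(a) Deleting an arc $(i,i+1)$ does not change $W_\sigma$. Inserting a singleton in a gap of height $h$ multiplies $W_\sigma$ by $t^h$.

(b) Let $\sigma$ have arcs $(a,i)$ and $(i+1,b)$, where $i$ is a closer and $i+1$ is an opener. Replace these arcs by $(a,i+1),(i,b)$ to get $\sigma'$, and by $(a,i+1),(i+1,b)$ to get $\sigma''$. Then
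$$qW_{\sigma'}=tW_\sigma+vW_{\sigma''}.$$

*Proof.* (a) The functional $E_{i+1,i}u\equiv E_{i+1,i}$ vanishes on $[\mathfrak u,\mathfrak u]$. If $i$ is a singleton, then $\xi_\sigma u$ splits along $\langle e_j:j\ne i\rangle\oplus\langle u^{-1}e_i\rangle$, and (3) applies with $k=1$.

(b) Let $\mathfrak u'=\{g\in\mathfrak u:g_{i,i+1}=0\}$, and let $2d'$ be the rank of the form on $\mathfrak u'$. Both $d'$ and $1+\mathfrak u'$ are invariant under $\mathrm{GL}\langle e_i,e_{i+1}\rangle$.

For $\xi=\xi_\sigma u$, the element $u^{-1}E_{i,i+1}$ commutes with $\xi$, so $d=d'$. For $\xi=\xi_{\sigma'}u$ or $\xi_{\sigma''}u$, we have $[\xi,u^{-1}E_{ai}]=E_{i+1,i}$, so $d=d'+1$.

Write $u=(1+\lambda E_{i,i+1})u'$ with $u'\in1+\mathfrak u'$. Right multiplication by the first factor fixes $\xi_\sigma$ and $\xi_{\sigma''}$. Under $\mathrm{GL}_2$ and the diagonal torus, $\xi_{\sigma'}(1+\lambda E_{i,i+1})$ is conjugate to $\xi_\sigma$ if $\lambda=0$, and to $\xi_{\sigma''}$ otherwise. ∎

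## 4. A lattice model

Let $\mathcal O=\mathbb F[[\pi]]$ and $K=\mathbb F((\pi))$. Let $\Omega_{h,m}$ be the set of data $\omega$ consisting of:

- lattices $\mathcal O^h=L_0\subset L_1\subset\dots\subset L_m$ in $K^h$, with successive quotients of length one;
- lattices $\pi L_m=\Phi_0\subset\dots\subset\Phi_h=\pi^{-1}L_m$, with successive quotients $\mathcal O/\pi^2$.

For a basis $f$ of $K^h$, let $\Lambda(f)$ be the ring of matrices, in that basis, with entries in $\mathcal O$ above the diagonal, $\pi\mathcal O$ on it, and $\pi^2\mathcal O$ below it. Take orthogonal complements with respect to the coefficient of $\pi$ in $\mathrm{tr}(zz')$. Then $\Lambda(f)$ is self-dual. Put
$$J_\tau=\mathrm{Hom}(L_\tau,L_{\tau-1}),\qquad\text{so that}\qquad J_\tau^\perp=\pi^2\mathrm{Hom}(L_{\tau-1},L_\tau)\subset J_\tau .$$
Choose $f$ with $\Phi_j=\Phi_{j-1}+\mathcal Of_j$, and define
$$\Lambda_0=\Lambda(e),\qquad \Lambda_\tau=(\Lambda_{\tau-1}\cap J_\tau)+J_\tau^\perp\ \ (1\le\tau\le m),\qquad\Lambda_{m+1}=\Lambda(f).$$
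The last lattice depends only on $\Phi$. All the $\Lambda_\tau$ are self-dual, and $\Lambda_{\tau-1}\cap\Lambda_\tau=\Lambda_{\tau-1}\cap J_\tau$ for $\tau\le m$. Set
$$\varepsilon(\omega)=\frac12\sum_{\tau=1}^{m+1}\dim\frac{\Lambda_{\tau-1}}{\Lambda_{\tau-1}\cap\Lambda_\tau},\qquad G_{h,m}=\sum_{\omega\in\Omega_{h,m}} t^{\varepsilon(\omega)}.$$

Now take $\sigma$ without singletons and $u\in U$. Put $\xi=\xi_\sigma u$ and $w_i=u^{-1}e_i$. For uniformly random $u$, the $w_i$ are independent and uniform in $e_i+F_{i-1}$.

Let $M_a$ be the $\mathcal O$-module generated by $e_1,\dots,e_a$, with a relation $\pi e_k=w_i$ for each arc $(i,k)$ with $k\le a$. By induction, $M_a$ is free on those $w_i$ ($i\le a$) not used in these relations, and
$$M_a=F_a\oplus\bigoplus_{\text{openers }o\le a}\pi\mathcal Oe_o.\tag4$$
Note that $\xi w_i=\pi^{-1}w_i$, except that $\xi w_i=0$ when $i$ is a closer.

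**Proposition 3.** There are integers $\kappa'(\sigma)$ such that
$$t^{(h-1)(m+h)/2}\,G_{h,m}=\sum_\sigma q^{\kappa'(\sigma)}W_\sigma,$$
summed over all $\sigma$ with word $\mathsf O^h\mathsf M^m\mathsf C^h$.

*Proof.* Here $n=m+2h$. Attach to $(\sigma,u)$ the datum $\omega$ with $L_\tau=M_{h+\tau}$ and $f_j=w_{n-h+j}$.

For an arc $(i,k)$, the module $M_k$ is determined by the line spanned by $w_i$ in $M_{k-1}/\pi M_{k-1}$. The index $i$ selects a Schubert cell of this projective space, and the line is uniform in that cell. Given all the $M_k$, the flag $\Phi$ is uniform among its $q^{\binom h2}$ possibilities, by (4). So the $\sigma$ partition $\Omega_{h,m}$ into sets whose sizes are powers of $q$, and $\omega$ is uniform on each set. It remains to prove
$$2d(\xi)=(h-1)(m+h)+2\varepsilon(\omega).\tag5$$

The radical of the form is the space of pairs $(g,b)\in\mathfrak u\times\mathfrak b$ with $g\xi-\xi g=b$. Put $y=g+\pi b$, and extend it to $\pi L_0$ by $\mathcal O$-linearity from $e_1,\dots,e_h$. The equations are
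$$ge_k=\pi^{-1}y(\pi e_k)\quad(k>h),\qquad bf_j=-\xi gf_j\quad(1\le j\le h).$$
We solve them column by column. The first $h$ columns give $h^2$ free parameters.

We claim that the solutions for the first $h+\tau$ columns induce exactly the maps $y:L_\tau\to L_\tau/\pi^2L_\tau$ that come from $\Lambda_\tau$. This is clear for $\tau=0$. Suppose that $y$ is represented on $L_{\tau-1}$ by $z\in\Lambda_{\tau-1}$, and let $k=h+\tau\le n-h$.

The requirement $ge_k\in F_{k-1}$ says that $z\in J_\tau$. If it holds, $be_k\in F_k$ is free. Then $y-z$ runs through all maps $L_\tau\to\pi L_\tau/\pi^2L_\tau$ vanishing on $L_{\tau-1}$. These are the maps induced by $J_\tau^\perp$, which proves the claim.

Finally, let $z\in\Lambda_m$ represent $y$. The last $h$ columns of $g$ and $b$ are determined, and $g\equiv z\pmod{\pi L_m}$. With $k=n-h+j$, the remaining requirements are $gf_j\in F_{k-1}$ and $\xi gf_j\in F_k$. Together they say that
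$$gf_j\in\langle f_1,\dots,f_{j-1}\rangle+\pi M_k,$$
that is, $z\in\Lambda_{m+1}$. Hence the radical has dimension $h^2+\sum_{k=h+1}^{n-h}k-2\varepsilon$. Subtracting this from $\binom n2$ gives (5). ∎

### Rank two

Lattice classes in $K^2$ are the vertices of the $(q+1)$-regular tree, and lines $\ell\subset K^2$ are its ends [S]. Two lattices are diagonal in a common basis. So their sum and intersection lie on the geodesic between them, at positions determined by their distance and relative index. The same holds, using rays, for the modules $L\cap\ell$ and $L+\ell$.

Hence any length computed from such modules by sums, intersections and powers of $\pi$ depends only on their indices and on the shape of the labelled subtree they span. The number of walks of given length that produce a given shape is polynomial in $q$, because each step goes either to a specified old neighbour or to any new one. We call these two facts the *tree principle*.

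For $h=2$, we have $\Lambda_0=\pi\,\mathrm{End}(\pi^{-1}\mathcal Oe_1+\mathcal Oe_2)$ and $\Lambda_{m+1}=\pi\,\mathrm{End}(L_m+\Phi_1)$. If $\Lambda_{\tau-1}=\pi\,\mathrm{End}(N)$, a computation in a common diagonal basis gives $\Lambda_\tau=\pi\,\mathrm{End}(N')$, where $N'$ is whichever of $L_{\tau-1},L_\tau$ is nearer to $N$. So $\varepsilon$ depends only on which steps of the walk $L_0,\dots,L_m,L_m+\Phi_1$ backtrack. Here the walk is regarded as arriving from the end $Ke_1$.

**Lemma 4.** Every $W_\sigma$ has coefficients in $\mathcal P+v^2R$.

*Proof.* By Lemma 2(a), we may assume that there are no singletons. Diagonal matrices that are constant on chains act on $u$ by conjugation and preserve $d(\xi_\sigma u)$. Modulo $v^2$, we therefore need only those $u$ that are block diagonal with respect to the chains, after at most one pair of chains is merged into a summand $X$. Every other summand $Y$ is a standard chain modulo $\mathfrak b$.

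It thus suffices to show that the joint distribution of $d(X)$ and the $d(X,Y)$ is tame. This is trivial if the two chains of $X$ do not overlap.

Otherwise, number the vertices of $X$ as $1,\dots,n'$. Let $o$ be the second opener and $c$ the first closer. The modules $M_o,\dots,M_c$ form a walk in the tree, arriving from the end $Ke_1$. If $(a-1,a)$ is an arc, the step to $M_a$ is uniform among the $q$ non-backtracking steps. Otherwise it backtracks. By Lemma 2(a), (5) and the preceding paragraph, $d(X)$ is constant.

Put $w'=w_c+\eta$, with $\eta$ Haar-uniform in $\pi\mathcal Oe_1+\pi\mathcal Oe_o$. Then $Kw'$ is the end of a uniformly random non-backtracking continuation of the walk. Define
$$\hat M_a=M_a\ \ (a<c),\qquad \hat M_a=M_a+Kw'\ \ (c\le a<n'),\qquad \hat M_{n'}=K^2.$$
By (4), $\hat M_a=F_a\oplus Z_a$. Here $Z_a$ is spanned by the opener summands in (4), by the $\pi^{-s}w'$ if $a\ge c$, and by the $\pi^{-s}w_{n'}$ if $a=n'$, for $s\ge1$.

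We have $\pi^{-1}Z_a\subset\hat M_a$, and $\pi^{-1}\equiv\xi\pmod{\hat M_a}$ on $F_a$. So replacing $(F_\bullet,\xi)$ by $(\hat M_\bullet,\pi^{-1})$ does not change the lengths in (3). These lengths are independent of $\eta$, so they involve only a bounded initial part of the continuation. The tree principle finishes the proof. ∎

## 5. Reduction to the lattice model

**Proposition 5.** If $\alpha(G_{h,m})\ne0$ for some $h$ and $m$, then Theorem A holds.

*Proof.* For a word $w$, let $\mathcal A(w)$ be the sum of $\alpha(W_\sigma)$ over all $\sigma$ with word $w$. By Proposition 3, Lemma 4 and (1), we have $\mathcal A(\mathsf O^h\mathsf M^m\mathsf C^h)\neq0$. Keep $h$ fixed, take $m$ minimal with this property, and put $k=h+m$.

For letters inserted in a gap of height $h$, Lemmas 2 and 4 give
$$\mathcal A(\cdots\mathsf{OC}\cdots)=t\,\mathcal A(\cdots\mathsf{CO}\cdots)+t^{2h}\mathcal A(\cdots\ \cdots),\tag6$$
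where the two letters are deleted in the last term.

Define $\alpha_k(g+v^kf)=\alpha(f)$ for $g\in\mathcal P$ and $f\in R$, and extend $\alpha_k$ linearly to $R$. Consider
$$\mathcal F(x)=\sum_n\alpha_k(N_n)\,x^n .$$
By Lemma 4, partitions with more than $k$ arcs contribute nothing. Inserting a singleton at height $i$ multiplies a term of (2) by exactly $t^i$. Hence $\mathcal F$ is a finite sum, over singleton-free $\sigma$ with at most $k$ arcs, of the terms
$$\alpha_k\big(v^{a(\sigma)}q^{\kappa(\sigma)}W_\sigma(t/q^2)\big)\,x^{n(\sigma)}\prod_{\text{gaps}}(1-xt^{\text{height}})^{-1}.$$
When $a(\sigma)=k$, the first factor is $\alpha(W_\sigma)$.

At least $h$ arcs start before the first gap of height $h$, and at least one starts between any two such gaps. So the pole at $x=t^{-h}$ has order at most $m+1$. This order is attained only by the words
$$\mathsf O^hw_1\cdots w_m\mathsf C^h,\qquad w_i\in\{\mathsf M,\mathsf{OC},\mathsf{CO}\},$$
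and these have exactly $k$ arcs.

In the leading Laurent coefficient, the three choices of $w_i$ have weights $t^{-h}$, $t^{-2h}/(1-t)$ and $t^{-2h}/(1-t^{-1})$. By (6), the $\mathsf{CO}$ terms cancel. The leading coefficient is therefore a nonzero multiple of
$$\sum_{j\le m}\binom mj t^{-hj}(1-t)^{j-m}\,\mathcal A(\mathsf O^h\mathsf M^j\mathsf C^h),$$
which is nonzero by the minimality of $m$.

So for large $n$ we have $\alpha_k(N_n)=\sum_{i\le k}p_i(n)t^{in}$, with $p_i\in\mathbb Q(t)[n]$ not all zero. Specializing $t$ to a transcendental real number greater than 1 shows that this is nonzero for all large $n$. Since $\alpha_k$ kills polynomials in $q$, Theorem A follows. ∎

## 6. The lattice model for large h

We show that $\alpha(G_{h,8h})\ne0$ for large $h$. Put $m=8h$ and $G=G_{h,m}$. By (5), $\varepsilon$ is an integer. **We work modulo $t^{30}$.** Implied constants are independent of $h$.

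### 6.1. Splitting

For a partition $S$ of $[h]$, call $\omega$ *$S$-split* if all $L_\tau$ and $\Phi_j$ decompose along the coordinate subspaces given by the parts of $S$. Then each $\Lambda_\tau$ decomposes into blocks. Accordingly, $\varepsilon$ is a sum of nonnegative contributions from parts and from pairs of parts.

The diagonal torus preserves $\varepsilon$. If the finest splitting of $\omega$ has $b$ parts, its orbit has size $v^{h-b}$.

Sums over data that split into singletons and at most one pair are tame, by the tree principle. This remains true under conditions on the contributions, or on positions relative to coordinate lattices. Hence
$$\alpha(G)=\sum_S\alpha(G_S).$$
Here $G_S$ is the sum over $S$-split data, and $S$ consists of singletons together with either one triple or two pairs.

### 6.2. Quiet indices and runs

Fix $S$. Define $y_i(\tau)$ by requiring that $L_\tau\cap(Ke_1+\dots+Ke_i)$ project onto $\pi^{-y_i(\tau)}\mathcal Oe_i$. Each step raises exactly one $y_i$ by 1, and we say that $i$ *makes* the step.

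Call $j$ *quiet* if $\{j\}\in S$ and the blocks of $\Lambda_0,\dots,\Lambda_{m+1}$ in row and column $j$ never change. A pair of dual blocks that changes contributes at least $1/2$ to $\varepsilon$. So at most $4+4\varepsilon\le120$ indices are not quiet.

Put $\Theta_j=\bigoplus_{i<j}\mathcal Oe_i\oplus\bigoplus_{i\ge j}\pi^2\mathcal Oe_i$. A singleton $j$ is quiet exactly when its row and column of $\Lambda_0$ lie in every $J_\tau$ and in $\Lambda_{m+1}$. Explicitly, this means that on every other part
$$\pi^{-y_j(\tau)}\Theta_j\subset L_\tau\subset\pi^{-y_j(\tau)-2}\Theta_j\ \ \text{for all }\tau,\qquad\Phi_{(j)}=\pi^{-y_j(m)-1}\Theta_j .\tag7$$
Here $\Phi_{(j)}$ is the member of $\Phi$ at which coordinate $j$ grows.

Extend the notation by $\Theta_{j+h}=\pi^{-2}\Theta_j$ and $y_{j+h}=y_j-2$. Then (7) is periodic, and we regard the indices as lying on the circle $\mathbb Z/h$. For quiet $j$, (7) gives
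$$y_i\ge y_j\ge y_{i'}\qquad\text{for all integers } i<j<i'.\tag8$$
It also gives $y_i(m)\equiv y_j(m)\pmod2$ for every singleton $i$.

A *run* is a maximal cyclic interval of non-quiet indices. It is *special* if it meets a non-singleton part of $S$, and *ordinary* otherwise.

Let $D(\tau)$ be the number of $i\in[h]$ with $y_i(\tau)$ odd. This is a $\pm1$ walk in $[0,h]$. It starts at 0 and ends within 4 of either 0 or $h$. Give its $k$-th up-step and its $k$-th down-step the *slot* $k\bmod h$.

The numbers of up-steps and down-steps made so far are $\sum_{i\in[h]}\lceil y_i/2\rceil$ and $\sum_{i\in[h]}\lfloor y_i/2\rfloor$. By (8), a step made by a quiet $j$ therefore has slot $j$, and a step made in a run has its slot in that run. In particular, $D$ determines $y_j(\tau)$ for every quiet $j$.

Consider a run with quiet neighbours $j<j'$. Call it *active* at time $\tau$ if $y_j(\tau)\ne y_{j'}(\tau)$. This means that the number of up-steps or of down-steps so far lies in $[j,j')$ modulo $h$. So at most two runs are active at once.

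On the coordinates belonging to runs, the inclusions in (7) amount to
$$L^-_\tau\subset L_\tau\subset L_\tau^+ .\tag9$$
Here $L_\tau^-$ and $L_\tau^+$ are the coordinate lattices with entries $\pi^{-y_{j'}(\tau)}\mathcal O$ and $\pi^{-y_j(\tau)}\mathcal O$ on each run. The last condition in (7) prescribes certain coordinate members of $\Phi$. These cut $\Phi$ into segments, in each of which only one run or one quiet coordinate changes.

### 6.3. Factorization

An entry of $\Lambda_0$ between two different runs is a product of entries in the column and the row of a quiet index. So it lies in all the rings $J_\tau$ and in $\Lambda_{m+1}$. By self-duality, $\Lambda_\tau$ differs from $\Lambda_0$ only within the diagonal blocks belonging to runs.

Fix $S$, $D$ and the set of runs. A datum $\omega$ then consists of independent choices on each ordinary run and on the union of the special runs. Each choice must satisfy (7), follow the steps of $D$, and have no quiet index. The quantity $\varepsilon$ is additive over these choices. Thus
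$$G_S=\sum_D\ \sum_{\text{runs}}z_D(S,\mathcal I)\prod_{I\text{ ordinary}}z_D(I),\tag{10}$$
where $\mathcal I$ is the set of special runs and each $z$ is the sum of $t^\varepsilon$ over the corresponding choices.

Each factor involves boundedly many coordinates and steps, so it lies in a finite set independent of $h$. Also $z_D(I)\in\mathbb Z[t]$ has $t$-adic order at least $|I|/4$.

Put $\delta=1/100$. Call $D$ *typical* if

- it stays below $h/2$;
- it visits $[0,200]$ at most $h^\delta$ times;
- it has no monotone stretch longer than $h^\delta$.

The number of other nonnegative walks is $O(2^m\exp(-h^{\delta/2}))$. For the first and third conditions this is standard. For the second, note that 201 down-steps after any visit would make the walk negative.

Call a run *regular* if its neighbours satisfy $1\le j<j'\le h$ and $y_j-y_{j'}\le1$ at all times. For typical $D$, the equality $y_j-y_{j'}=2$ forces $D\le j'-j$ at that time. So irregular runs are confined to $O(h^\delta)$ positions. If $D$ is typical and $D(m)\neq0$, then some special run is irregular.

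The next result is proved in §§7–8.

**Proposition 6.** Let $D$ be typical with $D(m)=0$, and let all special runs be regular. Then $\alpha(z_D(S,\mathcal I))=0$, unless $S$ has a triple that lies in a single run. In that case
$$\alpha(z_D(S,\mathcal I))\equiv c\,t^{29}\pmod{t^{30}}.$$
Here $c\ge0$ depends only on the length of the run and the position of the triple in it. For some choice, $c>0$.

### 6.4. Proof of Theorem A, assuming Proposition 6

Put $C_h=2^mh^{-3/2}$. There are $O(C_h)$ typical walks ending at height at most 4, and at least a constant times $C_h$ of them end at 0. By (10), each $D$ contributes $h^{O(1)}$ to $\alpha(G)$. So atypical walks are negligible. Fix a typical $D$.

*Ordinary runs.* For an arc $J$ of the circle, let $Z(J)$ be the sum of $\prod z_D(I)$ over families of disjoint, non-adjacent intervals in $J$. This sum factors over mutually non-adjacent collections of intervals. So $\log Z(J)$ contains only monomials in the $z_D(I)$ whose intervals have connected union, as in the usual Mayer expansion. Modulo $t^{30}$, this union has length at most 120.

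The weight of a regular ordinary run depends only on its length (see §7). So there is a fixed $f\in t\,\mathbb Q[t]$ such that, for any special runs, the sum over ordinary runs in (10) equals
$$\exp\big(hf+t\,O(h^\delta)\big)=e^{hf}\big(1+t\,O(h^{29\delta})\big).$$
The bounds refer to coefficients.

*Irregular special runs.* Join two special runs if they are ever active at the same time. If the resulting graph is disconnected, the data split along its components, by (9). Then either a part of $S$ splits further, or $z_D(S,\mathcal I)$ is a product of two sums with one pair each. In both cases it is tame.

While a given run is active, only $O(h^\delta)$ steps occur. There are at most four special runs. So there are only $O(h^{4\delta})$ choices of $(S,\mathcal I)$ with a connected graph and an irregular run.

*Conclusion.* If $D(m)=0$, the positive term of Proposition 6 can be placed in $h-O(h^\delta)$ regular positions. Hence, for some $c_1>0$, the coefficient of $t^{29}$ in $e^{-hf}\alpha(G)$ is at least
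$$C_h\big(c_1h-O(h^{33\delta})\big).$$
This is positive for large $h$. So $\alpha(G)\ne0$, and Proposition 5 gives Theorem A. ∎

## 7. Regular runs

Let $I_a$ be the special runs, all regular. The same description applies to a regular ordinary run. Put
$$H_a=\mathbb F^{I_a},\qquad \mathfrak d=\bigoplus_a\mathrm{End}(H_a),$$
and let $\mathfrak n\subset\mathfrak d$ be the strictly upper triangular part.

By (9), $V_\tau=L_\tau/L_\tau^-$ is a subspace of the sum of the active $H_a$. Each run is active during eight time intervals, which we call its *passages*. Let $A_\tau$ be the set of elements of $\mathfrak n$ that preserve $V_1,\dots,V_\tau$. We claim that on these runs
$$\Lambda_\tau=A_\tau+\pi A_\tau^\perp+\pi^2\mathfrak d[[\pi]],$$
together with the constant entries between runs. Here $\perp$ refers to the trace form on $\mathfrak d$.

This holds for $\tau=0$, and steps made elsewhere change nothing. At a step made in these runs, the right side is self-dual, lies in $J_\tau$, and contains $\Lambda_{\tau-1}\cap J_\tau$. So it contains $\Lambda_\tau$, and hence equals it.

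On these runs, $\Phi$ is obtained from a final flag in each $H_a$ by applying $1+\pi\gamma$. Here $\gamma\in\mathfrak d$ is block diagonal for $S$, and a uniform $\gamma$ gives a uniform lift.

Let $\mathfrak n'$ be the nilradical of the final flags, and put $A=A_m\cap\mathfrak n'$. Let $\beta$ be the form $\mathrm{tr}(\gamma[\cdot,\cdot])$ on $A$. Modulo $\pi^2$, the intersection $\Lambda_m\cap\Lambda_{m+1}$ has dimension $\dim\mathrm{rad}\,\beta+\dim(A_m+\mathfrak n')^\perp$. Therefore
$$\varepsilon=\dim\mathfrak n/A+\tfrac12\,\mathrm{rank}\,\beta.\tag{11}$$
This holds separately for each pair of dual blocks, so the same data decide whether an index is quiet.

**Lemma 7.** The sum $z_D(S,\mathcal I)$ is tame if $S$ has two pairs, or a triple that meets several runs.

*Proof.* Fix which part grows at each step of $L_\bullet$ and of $\Phi_\bullet$. The number of lists of points of a projective line with a given coincidence pattern is polynomial in $q$.

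*Two pairs.* Let them span the planes $X$ and $X'$. Apart from $\gamma$, the data are lists of points in $\mathbb P(X)$ and $\mathbb P(X')$. They are constrained only by coincidences or non-coincidences with each other and with the coordinate points. The pattern determines all blocks of $A$ that involve a singleton.

If $A\cap\mathrm{End}(X)\ne0$, every point chosen in $X$ is the first coordinate point, so $X$ splits into coordinate lines. The pattern then determines all blocks of $A$. It also determines the rank of $\beta$ once we know which of the at most two relevant entries of $\gamma$ vanish, because the torus rescales these entries. The same applies to $X'$.

Otherwise $\beta=0$, and only the two blocks between $X$ and $X'$ remain. The number of singular maps in each block is determined by the pattern. By triangularity, at most one of the two blocks can contain an invertible map.

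For that to happen, its conditions must match $s$ distinct points of one line bijectively with $s$ distinct points of the other. If $s\le3$, the block has dimension $4-s$. If $s>3$, it has dimension 1 or 0, according as a projectivity realizes the matching or not. The first alternative is counted by choosing the projectivity and then a pattern on a single line. So it is tame.

*A triple.* Let it span $X$. If it meets three runs, at most two of its coordinates are active at once. Each step then adds a coordinate vector or one of $q-1$ other lines, and (11) does not depend on which of these lines is chosen.

If it meets two runs, write $X=X_1\oplus X_2$ accordingly, with $\dim X_1=2$. Then $A$ depends on the subspaces $V_\tau\cap X$ only through their intersections with, and projections to, the $X_i$. So (11) depends only on a coincidence pattern in $\mathbb P(X_1)$ and on whether one entry of $\gamma$ vanishes.

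A passage of one run overlaps at most one passage of the other, and two overlapping passages give a flag of $X$. The number of flags with prescribed intersections and projections is $0$, $1$ or $q-1$. So the sum is tame. ∎

## 8. Ten flags in a plane

It remains to treat a single regular run containing a triple, which spans $X\cong\mathbb F^3$. The initial flag, the eight passages and the final flag give ten $S$-split flags. The $r$-th consists of

- a *shuffle*, that is, an ordering of the singletons and three letters $X$;
- a flag $x_r\subset\ell_r$ of $X$, viewed as a point and a line of $\mathbb P(X)$.

By $\mathrm{GL}(X)$-symmetry, we may let the first flag of $X$ vary too, and divide by $(q+1)(q^2+q+1)$.

Fix the shuffles. For a singleton $i$, let $F_r(i)\in\{0,x_r,\ell_r,X\}$ be the subspace reached when $i$ occurs in the $r$-th shuffle. Put
$$P_i=\bigcap_rF_r(i),\qquad Q_i=\sum_rF_r(i).$$
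Write $i\prec i'$ if $i$ precedes $i'$ in every shuffle, and let $\iota$ be the number of incomparable pairs.

The blocks of $A$ are the $P_i$, the annihilators of the $Q_i$, a copy of $\mathbb F$ for each relation $i\prec i'$, and the algebra $A_X$ of nilpotent maps preserving all ten flags of $X$.

### 8.1. Degenerate tuples

Suppose that $A_X\ne0$. Then $A_X$ contains a map of rank one, with image $x_0$ and kernel $\ell_0$. Every flag has $x_r=x_0$ or $\ell_r=\ell_0$. So all $\dim P_i$ and $\dim Q_i$ are determined by coincidence patterns among the points of $\ell_0$ and among the lines through $x_0$. There are three cases.

- If neither the $x_r$ nor the $\ell_r$ are all equal, then $(x_0,\ell_0)$ is unique and $\dim A_X=1$.
- If only the $x_r$ are all equal, then $A_X=\mathrm{Hom}(X/x_0,x_0)$. A nonzero functional on it defines one more line through $x_0$, which we include in the pattern. The dual case is the same.
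- If all the flags are equal, then $A_X$ is the strictly triangular algebra.

The pairing of $P_i$ with the annihilator of $Q_i$ has rank at most one. In each case, the rank of $\beta$ on each pair of dual blocks is therefore determined by the pattern and by which coordinates of $\mathrm{tr}(\gamma\,\cdot)|_{A_X}$ vanish. So these tuples make a tame contribution. They also make a tame contribution under any weight that depends only on the $\dim P_i$ and $\dim Q_i$.

### 8.2. Expansion

Now suppose that $A_X=0$. Then $\beta=0$, and (11) becomes
$$\varepsilon=3+\iota+\sum_i(\dim Q_i-\dim P_i).$$
For each $i$ we have $P_i=0$ or $Q_i=X$, because $\mathrm{Hom}(X/Q_i,P_i)\subset A_X$.

So $i$ is quiet exactly when it is comparable with all other singletons and $F_r(i)$ is always $0$ or always $X$. This is a condition on the shuffles alone, and we omit such shuffles. Also,
$$t^{\dim Q_i-\dim P_i}=t^{\dim Q_i}+t^{\operatorname{codim}P_i}-t^3 .$$
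We use the right side for all tuples of flags. By §8.1, this changes the sum only by a tame amount. Expand the product over $i$, and call $i$ *low*, *high* or *neutral* according to the term chosen.

For subspaces $Q\subset Y$, the $q$-binomial theorem gives
$$t^{\dim Q}=\sum_{Q\subset Q'\subset Y}t^{\dim Q'}\prod_{0\le s<\dim Y/Q'}(1-q^st).$$
Apply this to the low indices, from the top of $\prec$ downwards. For the index $i$, take $Y$ to be the intersection of the $Q'_{i'}$ already chosen for low $i'\succ i$. Treat the high indices dually.

We obtain a sum over subspaces $Q'_i$ for low $i$ and $P'_i$ for high $i$, where each of the two families is increasing for $\prec$. The terms are
$$\pm\,t^E\,(1+O(t))\prod_{r=1}^{10}n_r,\tag{12}$$
$$E=3+\iota+\sum_{\text{low}}\dim Q_i'+\sum_{\text{high}}\operatorname{codim}P'_i+3\,\#\{\text{neutral}\}.$$
The sign is $+$ if no index is neutral. The factor $n_r$ counts the flags $(x_r,\ell_r)$ with $F_r(i)\subset Q'_i$ for low $i$ and $P_i'\subset F_r(i)$ for high $i$.

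Call the proper nonzero $Q'_i$ *low points* and *low lines*. Call the proper nonzero $P_i'$ *high points* and *high lines*. Let $\mathcal C$ be the configuration consisting of all of these, the meets of pairs of low lines, and the joins of pairs of high points.

If the conditions defining $n_r$ are consistent, they leave $x_r$ free, confine it to a line of $\mathcal C$, or make it equal to a point of $\mathcal C$. The dual statement holds for $\ell_r$. Hence (12) depends only on the labelled incidence structure of $\mathcal C$. By Lemma 1(a), only configurations with at least eight points and at least eight lines can make a non-tame contribution.

### 8.3. The smallest exponent is 29

Let $a$ be the number of distinct low lines. Let $a'$ be the number of distinct low points that lie on at most one low line. Define $b$ and $b'$ dually, for high points and high lines. Low indices whose subspaces are not nested are incomparable, and likewise for high indices. Hence
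$$E\ge3+\varphi(a,a')+\varphi(b,b'),\qquad\varphi(a,a')=2a+a'+\binom a2+\binom{a'}2+a'\max(a-1,0).$$
Having eight points and eight lines requires
$$\binom a2+a'+b\ge8,\qquad\binom b2+b'+a\ge8.$$
Suppose also that $E\le29$. By duality, assume that $a\ge b$.

- If $a\le3$, then $\binom a2+a'\ge5$ and $\binom b2+b'\ge5$. Both values of $\varphi$ are then at least 15, which is impossible.
- If $a=4$, then $\varphi(b,b')\le12$, so $(b,b')$ is $(0,4)$, $(1,4)$ or $(3,1)$. The first two need $a'\ge1$, and $\varphi(4,1)=18$ is too large.
- If $a=5$, then $\varphi(b,b')\le6$, so $(b,b')=(0,3)$.
- If $a\ge6$, then $\varphi(a,a')\ge27$, which is impossible.

Thus $E=29$, and $(a,a',b,b')$ is $(5,0,0,3)$ or $(4,0,3,1)$. Equality holds in the bound for $E$. So exactly eight indices contribute to the two sums in $E$, and no index is neutral.

### 8.4. Positivity

Fix the shuffles, the low and high indices, and the dimensions, in one of these two cases. By Lemma 1(a), we may restrict the sum to configurations with eight distinct lines. These are either

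- five low lines and three high lines, or
- four low lines, one high line, and the three sides of the triangle of high points.

For a triple $T$ of these lines, let $\zeta_T$ be the indicator that they are concurrent. Every point of $\mathcal C$ is the meet of two low lines or of two sides. So every incidence or coincidence in $\mathcal C$ has as its indicator a constant or a product of $\zeta_T$'s, where each $T$ contains two low lines or two sides.

Each $n_r$ is a product of such indicators with one of the following: a constant in $\mathbb N[q]$, or $1+q\cdot[\text{a coincidence}]$, or $q+1+q\cdot[\text{an incidence}]$. The monotonicity conditions are also products of such indicators.

So we are summing, over 8-tuples of distinct lines, a polynomial in the $\zeta_T$ with coefficients in $\mathbb N[q]$. In the second case there is one further factor $1-\zeta_{T_0}$, where $T_0$ is the triple of sides.

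We have $|\mathrm{PGL}_3(q)|/\big((q+1)(q^2+q+1)\big)=q^3v^2$. By Lemma 1(b), the normalized sum of a monomial therefore has $\alpha=1$ if its triples form a copy of MK, and $\alpha=0$ otherwise.

A monomial containing $\zeta_{T_0}$ cannot form a copy of MK. Each of its other seven triples would contain at most one side, and hence two low lines. These pairs would be distinct, but four low lines form only six pairs. So the negative terms contribute nothing, and $c\ge0$ in Proposition 6.

### 8.5. A positive term

Label the lines by $\mathbb Z/8$, so that the triples of MK are
$$013,\ 124,\ 235,\ 346,\ 457,\ 560,\ 671,\ 702.$$
Take sides $0,1,2$, high line $4$, and low lines $3,5,6,7$. The high points are the vertices $p_{01},p_{02},p_{12}$. Use a run of length 11, in the initial order: the four low indices, the triple, the four high indices.

In every shuffle, put the low indices before the high ones, and put $p_{12}$ before $4$. Monotonicity then imposes $\zeta_{124}$. Unless stated otherwise, let $F_r(i)=0$ for low $i$ and $F_r(i)=X$ for high $i$. Use one shuffle for each of the seven remaining triples.

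- For $013$ and $702$, put $F_r=x_r$ at the low line and at the vertex of the triple.
- For $235$, $560$ and $671$, put $F_r=x_r$ at the two low lines, and $F_r=\ell_r$ at the two vertices on the side.
- For $346$ and $457$, put $F_r=x_r$ at the two low lines, and $F_r=\ell_r$ at $p_{12}$ and at $4$.

Given $\zeta_{124}=1$, each of these shuffles has $n_r=\zeta_T$ or $n_r=(q+1)\zeta_T$.

Three shuffles remain, including the initial one. In two of them, take opposite orders of the low indices, and order the high indices as $(p_{12},4,p_{01},p_{02})$ and $(p_{02},p_{01},p_{12},4)$. Let the third repeat one of these.

Then no index is quiet, $\iota=6+5$, and $E=3+11+8+7=29$. The product of the indicators is exactly the MK monomial. Hence $c>0$.

This proves Proposition 6, and with it Theorem A and Corollary B. ∎
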